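\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Qbar}{\bar{\QQ}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\GCD}{\operatorname{GCD}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avol}{\widehat{\operatorname{vol}}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title[A Quasi-Polynomial Bound for Common Divisors]
{A Quasi-Polynomial Bound for Common Divisors of Elliptic
Divisibility Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

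\begin{abstract}
Let $E/k(T)$ be an elliptic curve with constant $j$-invariant in
characteristic zero, and let $P,Q\in E(k(T))$ be independent. Silverman
proved that $\deg\gcd(D_{mP},D_{nQ})$ is bounded by a constant depending
on $E$, $P$ and $Q$. We show that it is at most
\[
  \exp\bigl(c\log^2(s+2)\bigr),
\]
where $s$ is the number of places of bad reduction and $c$ is absolute.
For points on two such curves over a function field of genus~$g$, the
same holds with $g+s$ in place of~$s$. Examples show that a bound of
this kind must grow at least linearly. The main step is to prove that a
map from a curve of genus $g$ to an abelian variety takes torsion values
at no more than $\exp(c\log^2g)$ points, unless its image is a point or a
translate of an elliptic curve.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. Ailon
and Rudnick~\cite{AR} showed that $\gcd(a^n-1,b^n-1)$ has bounded degree
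when $a,b\in k[T]$ are multiplicatively independent. For the elliptic
version, fix a minimal Weierstrass equation over $k[T]$ for an elliptic
curve $E/k(T)$, and let $D_P^2$ be the denominator of the $x$-coordinate
of a point~$P$. Silverman~\cite{Sil} conjectured that
$\deg\gcd(D_{mP},D_{nQ})$ is bounded for independent points $P$ and $Q$,
and he deduced the case $j(E)\in k$ from Raynaud's theorem on torsion
points.

The conjecture has since been settled. Ghioca, Hsia and
Tucker~\cite{GHT} proved it for arbitrary $j$ when $k=\Qbar$ (see also
Masser and Zannier~\cite{MZ}), and Barroero, Capuano and
Turchet~\cite{BCT} extended it to split semiabelian schemes. What
remains is to determine the size of the bound.

For constant $j$ one has to count torsion points on a curve in an
abelian surface, and the degree of this curve grows with the heights of
$P$ and~$Q$. The uniform theorem of Gao, Ge and K\"uhne~\cite{GGK} gives
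a bound that depends on this degree. Dolce and Zucconi~\cite{DZ} bound a
single greatest common divisor by a power of the logarithm of the
degree, with unspecified dependence on the genus. For a curve in its own
Jacobian, bounds in terms of the genus alone are due to Dimitrov, Gao
and Habegger~\cite{DGH}, K\"uhne~\cite{Ku} and Yuan~\cite{Yu21}, and Yu,
Yuan and Zhou~\cite{YYZ} made them polynomial. They do not apply to a
quotient of the Jacobian by a subgroup of positive dimension, which is
the situation here.

Our bound involves neither the points nor the coefficients of~$E$, and
it is quasi-polynomial in the one parameter that is left.

\begin{theorem}
\label{thm:intro}
There is an absolute constant $c$ with the following property. Let
$E/k(T)$ have constant $j$-invariant and $s$ places of bad reduction,
and let $P,Q\in E(k(T))$ be independent. Then
\[
  \deg\gcd(D_{mP},D_{nQ})\le\exp\bigl(c\log^2(s+2)\bigr)
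  \qquad\text{for all $m,n\ge1$.}
\]
\end{theorem}

Theorem~\ref{thm:gcd} gives this in the generality
of~\cite[Theorem~8]{Sil}, together with a lower bound for the density of
the $n$ with $\gcd(D_{nP},D_{nQ})=\gcd(D_P,D_Q)$. It rests on the
following substitute for Raynaud's theorem. For a curve $C$ of genus
$g\ge2$, let $r(C)$ be the largest length of a chain
$C=C_r\to\dots\to C_0$ of covers of degree at least~$2$ between curves
of genus at least~$2$. The Hurwitz formula gives $r(C)\le\log_2(g-1)$.

\begin{theorem}
\label{thm:torsion}
Let $C/k$ be a smooth projective curve of genus $g\ge2$, and let
$f:C\to A$ be a morphism to an abelian variety whose image is neither a
point nor a translate of an elliptic curve. Then
\[
  \#f^{-1}(A_\tors)\le g^{c(r(C)+1)}\le\exp(c'\log^2g),
\]
where $c$ and $c'$ are absolute constants.
\end{theorem}

The bound is polynomial whenever $r(C)$ is bounded. That some bound in
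terms of $g$ exists is a statement of Zilber--Pink type,
cf.~\cite{Stoll}, and a preprint on that conjecture for mixed Shimura
varieties has just appeared~\cite{OAI}. We have not consulted it and use
no case of the conjecture. Our concern is the rate of growth in~$g$. We
do not reach a linear bound, and we do not treat nonconstant~$j$; see
Remarks~\ref{rem:lower} and~\ref{rem:open}.

The proof has two parts. In Section~\ref{sec:height} we use the
negativity of the diagonal of $C\times C$ to show that the height of
$f(x)$ controls the height of a suitable quotient of~$C$, whatever the
degree of~$f$. A quotient is unavoidable, because $f$ may be close to a
map that factors through a smaller curve. In Section~\ref{sec:torsion}
we therefore split $f$ along a tower of quotients, give pieces of very
different degrees separate variables, and apply a zero estimate to a
small section on the resulting product of curves. The use of such
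sections goes back to Vojta~\cite{Voj} and Faltings~\cite{Fa91}. The
closest argument that we know is that of Barroero, Dill and
K\"uhne~\cite{BDK} for the maps $(x,y)\mapsto nx-y$ on a fixed product
of two curves.

\section{Preliminaries}
\label{sec:prelim}

This section collects the results from Arakelov theory that we need and
proves four lemmas. Until Section~\ref{sec:gcd}, the curves $C,C',C_i$
are smooth and projective over $\Qbar$ with genus between $2$ and~$g$,
unless we say otherwise. A cover between two of them has degree less
than~$g$. ``Almost all'' means all but finitely many. Line bundles and
divisors may have rational coefficients.

\begin{list}{}{\setlength{\labelwidth}{4em}\setlength{\leftmargin}{5em}
\setlength{\labelsep}{1em}}
\item[$\lesssim$] $X\lesssim Y$ means $X\le g^cY$ with $c$ absolute. The
constants in $\ll$ and $O(\cdot)$ are absolute.
\item[$n_v$] $[k_{0,v}:\QQ_v]/[k_0:\QQ]$, where $v$ is a place of a
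number field $k_0$ over which all data are defined and semistable.
Heights and arithmetic intersection numbers are normalized with these
weights.
\item[$\bar M(u)$] the adelic line bundle $\bar M$ (see~\cite{Zh95})
with its archimedean metrics scaled so that all heights increase by~$u$.
\item[$e(\bar M)$] the essential minimum of the height $h_{\bar M}$.
\item[$\bar L$] a symmetric ample line bundle on an abelian variety $A$,
with its canonical metrics. It is nef, and we write
$\|a\|^2=h_{\bar L}(a)$.
\item[$d(f)$] $\deg f^*L$, for a map $f$ from a curve to~$A$. This is a
quadratic form in $f$, positive unless $f$ is constant.
\item[$|D|^2$] the N\'eron--Tate height, for twice the theta divisor, of
a divisor class $D$ of degree zero on~$C$.
\item[$h_C(x)$] $|x-\kappa_C|^2$, where $\kappa_C=K_C/(2g_C-2)$.
\item[$\bar N_C$] the nef bundle with height $h_C$ pulled back from the
Jacobian. Its class is $2g_C\kappa_C$, and its curvature is $2g_C$ times
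the canonical probability measure $\mu_v$ of~\cite{Zh93}.
\item[$H(C)$] the self-intersection $\bar N_C^2$.
\end{list}

A \emph{small section} of $\bar M$ is a nonzero section of a positive
multiple of $M$ with supremum norm at most $1$ at every place. One
exists if the arithmetic volume $\avol(\bar M)$ is positive.

\begin{theorem}
\label{thm:facts}
Let $\bar U,\bar V$ be nef adelic line bundles on a projective variety
$X$ of dimension~$n$.
\begin{enumerate}
\item[(a)] \textup{(Zhang~\cite{Zh95})} If $V$ is ample, then
$e(\bar V)\le\bar V^{n+1}/V^n\le(n+1)e(\bar V)$. Moreover, for $u>0$ the
bundle $\bar V(u)$ has small sections that do not vanish at any point of
a given finite set.
\item[(b)] \textup{(Yuan~\cite[Theorem~2.2]{Yu08}, with Minkowski's
theorem)} For real $u$,
\[
  \avol\bigl((\bar U-\bar V)(u)\bigr)\ge\bar U^{n+1}
  -(n+1)\bar U^n\bar V+(n+1)u\vol(U-V).
\]
\item[(c)] \textup{(Chen~\cite{Chen}, Yuan~\cite{Yu09})} If
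$\avol(\bar M)>t>0$, then on some birational model of $X$ the pullback
of $\bar M$ is the sum of an effective adelic divisor and a nef bundle
$\bar W$ with $W$ ample and $\bar W^{n+1}>t$.
\item[(d)] \textup{(Faltings, Hriljac; see~\cite{Zh93})} If $\bar D$ is
a difference of nef bundles on $C$ and has degree zero, then
\[
  -\bar D^2=|D|^2+\sum_vn_v\mathcal E_v,
\]
where $\mathcal E_v\ge0$ is the Dirichlet energy of a potential for the
curvature of $\bar D$ at~$v$.
\end{enumerate}
\end{theorem}

Parts (b) and (c) are stated in the sources for hermitian models. They
pass to adelic bundles by uniform approximation of the metrics.

If $\alpha$ is a divisor class of degree one, then the bundle with
height $|x-\alpha|^2$ has self-intersection
$H(C)+4(g_C-1)|\alpha-\kappa_C|^2$. Also $H(C)$ is $g_C/(g_C-1)$ times
Zhang's admissible self-intersection $\omega_a^2$. (See~\cite{Zh93}
or~\cite[\S1.4]{Yu21}.) So by Theorem~\ref{thm:facts}(a),
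\begin{equation}
\label{eq:bog}
  |x-\alpha|^2\le t\text{ for infinitely many }x
  \quad\Longrightarrow\quad H(C)+|\alpha-\kappa_C|^2\lesssim t.
\end{equation}
Let $\varphi_v$ be Zhang's local invariant~\cite{Zh10}. De
Jong~\cite{dJ} proved that
\begin{equation}
\label{eq:dJ}
  \omega_a^2\ge\frac{2}{3g_C-1}\sum_vn_v\varphi_v.
\end{equation}
For finite $v$, Cinkir~\cite[Theorem~2.11]{Cin} proved that $39\varphi_v$
is at least the total length of the reduction graph. We need an
archimedean counterpart. Estimates of this kind with explicit constants
are in~\cite{YYZ}; the rough form below has a short proof.

\begin{lemma}
\label{lem:riemann}
Let $Y$ be a compact Riemann surface with genus between $2$ and $g$ and
canonical measure~$\mu$. Let $l$ be the length of its shortest closed
hyperbolic geodesic, and put $\lambda=\max\{1,1/l\}$.
\begin{enumerate}
\item[(a)] Every point is the center of an embedded closed unit disc on
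which $\mu$ has density $O(1)$, and such that the uniform measure $\nu$
on the boundary circle makes the energy of $\nu-\mu$ at most
$O(g\lambda)$.
\item[(b)] $\lambda\lesssim\varphi(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho$ be the minimum of $1$ and the injectivity radius, and
divide the hyperbolic length element by~$\varrho$. The collar lemma
shows that the new metric has area $O(g\lambda)$. The hyperbolic ball of
radius $\varrho(x)/2$ about $x$ is a conformal disc on which the new
metric is uniformly comparable to the Euclidean one. On the concentric
disc of half the radius, a holomorphic form of $L^2$-norm one (a
\emph{unit form}) is $O(1)$, and so is its derivative. These smaller
discs are the ones we use.

(a) The density bound follows, since $\mu$ is an average of measures
$|\omega|^2$ for unit forms~$\omega$. Cover $Y$ by $O(g\lambda)$ balls of
a small fixed radius with bounded overlap. For a Lipschitz function $u$,
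the Poincar\'e inequality bounds the difference of the means of $u$ on
two neighboring balls by the local $L^2$-norm of~$du$. Summing along a
chain and applying Cauchy--Schwarz, we find that
\begin{equation}
\label{eq:chain}
  \text{any two of these means differ by }
  O\bigl(\sqrt{g\lambda}\,\|du\|_2\bigr).
\end{equation}
The Poincar\'e and trace inequalities put $\int u\,d\mu$ and
$\int u\,d\nu$ within the same distance of the means. Hence
$\bigl(\int u\,d(\nu-\mu)\bigr)^2\ll g\lambda\|du\|_2^2$, which is the
energy bound.

(b) Up to an absolute factor, $\varphi(Y)$ is the sum of the energies of
the measures $\frac i2\omega_a\wedge\bar\omega_b-\delta_{ab}\mu$, where
$(\omega_a)$ is any orthonormal basis of holomorphic forms~\cite{Zh10}.
So for unit forms $\omega,\omega'$,
\begin{equation}
\label{eq:test}
  \Bigl(\int u\,\bigl(|\omega|^2-|\omega'|^2\bigr)\Bigr)^2
  \ll\varphi(Y)\|du\|_2^2.
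\end{equation}
Any $|\omega|^2$ has density $\gg1/(g\lambda)$ at some point. Take
$\omega'$ vanishing there, and let $u$ be a bump function whose radius
is a small multiple of $(g\lambda)^{-1/2}$. This gives
$\varphi(Y)\gg(g\lambda)^{-4}$, so we may assume that $\lambda$ exceeds a
large fixed power of~$g$.

The collar of the shortest geodesic $\gamma$ is then conformally a
cylinder $w=t+i\theta$ with $|t|\le2M$, $\theta\in\RR/\ZZ$ and
$M\gg\lambda$. By Fourier expansion, a unit form equals
$(p+O(e^{-M}))\,dw$ on $|t|\le M$, where $ip$ is its period
on~$\gamma$.

Suppose that $Y\smallsetminus\gamma$ is connected. The harmonic form
$\xi$ dual to $\gamma$ is the differential of a function that jumps by
$1$ across~$\gamma$. Applying~\eqref{eq:chain} on the cut surface gives
$\|\xi\|_2^2\gg1/(g\lambda)$. Since $\int_\gamma*\xi=\pm\|\xi\|_2^2$, the
unit form $\omega$ proportional to $\xi+i{*\xi}$ has
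$|p|^2\gg1/(g\lambda)$. Take $\omega'$ with period zero, and take
$u=\max\{0,1-|t|/M\}$, extended by zero. Then~\eqref{eq:test} gives
$\varphi(Y)\gg M/g^2$.

Suppose instead that $\gamma$ separates $Y$ into $Y_+$ and $Y_-$. Both
have positive genus, and $p=0$ for all forms. Let $\xi$ be a real
harmonic form of norm one that is exact on $Y_-$. Cutting off its
primitive in $|t|\le1$ gives a cohomologous form of squared norm
$\int_{Y_+}|\xi|^2+O(e^{-M})$. Harmonic forms minimize the norm, so the
unit form $\omega$ proportional to $\xi+i{*\xi}$ has mass $1-O(e^{-M})$
on~$Y_+$. In the same way we find $\omega'$ concentrated on~$Y_-$. Let
$u$ pass linearly from $0$ to $1$ across $|t|\le M$ and be locally
constant elsewhere. Then~\eqref{eq:test} gives $\varphi(Y)\gg M$.
\end{proof}

For $x\in C(\Qbar)$ and a place $v$, let $\iota_v$ be a parametrization
by the unit disc, with $\iota_v(0)=x$, of the following disc
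in~$C(\CC_v)$. For finite $v$ it is the residue disc of $x$ in the
minimal regular model. For infinite $v$ it is the disc of
Lemma~\ref{lem:riemann}. With $t$ any local parameter at $x$, put
\[
  \ell(x)=-\sum_vn_v\log\bigl|(t\circ\iota_v)'(0)\bigr|_v.
\]
We extend maps $f:C\to A$ linearly to divisor classes, so $f(\kappa_C)$
is defined up to torsion.

\begin{lemma}
\label{lem:compare}
Write $H=H(C)$ and $h=h_C$, and let $x\in C(\Qbar)$.
\begin{enumerate}
\item[(a)] $1\lesssim H$ and $\ell(x)\lesssim H+h(x)$.
\item[(b)] For every $f:C\to A$,
\[
  \|f(x)-f(\kappa_C)\|^2\le d(f)h(x)
  \lesssim d(f)H+\|f(x)-f(\kappa_C)\|^2.
\]
\item[(c)] For every cover $\pi:C\to C'$ we have
$h(x)\lesssim H+h_{C'}(\pi x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\lambda_v$ be the total length of the reduction graph for
finite $v$, and the number in Lemma~\ref{lem:riemann} for infinite~$v$.
By~\eqref{eq:dJ}, Cinkir's bound and Lemma~\ref{lem:riemann}(b),
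\[
  1\le\sum n_v\lambda_v\lesssim H.
\]
Let $\bar x$ be the divisor $x$ with Green functions $-\log|z|_v$ at
$\iota_v(z)$ and zero outside the discs. It is effective, and
$\bar x^2=-\ell(x)$. Put $\bar N=\bar N_C/(2g_C)$. At a finite place the
curvature of $\bar x-\bar N$ is a difference of two probability measures
on the reduction graph, so its energy is at most~$\lambda_v$.
Theorem~\ref{thm:facts}(d) and Lemma~\ref{lem:riemann}(a) now give
\begin{equation}
\label{eq:xN}
  \ell(x)+2\bar x\bar N-\bar N^2=-(\bar x-\bar N)^2\lesssim H+h(x).
\end{equation}
Since $\bar x\bar N\ge0$ and $\bar N^2\le H$, this proves~(a).

(b) We may assume that $f$ is nonconstant and scale $L$ so that
$d(f)=1$. The pullback of $L$ to the Jacobian has nonnegative
eigenvalues with sum $1$ relative to the theta divisor. Hence
$\bar N_C-\bar\Lambda$ is nef, where
$\bar\Lambda=(f-f(\kappa_C))^*\bar L$. This proves the first inequality,
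and it shows that $-(\bar N-\bar\Lambda)^2\le2\bar N\bar\Lambda\le H$. It
also bounds the curvature of $\bar\Lambda$ by $2g\mu_v$, so that
$\bar x\bar\Lambda\le h_{\bar\Lambda}(x)+O(g)$. By~\eqref{eq:xN} and
Cauchy--Schwarz,
\begin{align*}
  \frac{h(x)}{2g}\le\bar x\bar N
  &=\bar x\bar\Lambda+(\bar x-\bar N)(\bar N-\bar\Lambda)
    +\bar N(\bar N-\bar\Lambda)\\
  &\lesssim h_{\bar\Lambda}(x)+\sqrt{H(H+h(x))},
\end{align*}
and the second inequality follows.

(c) Apply (b) to the map from $C$ to the Jacobian of~$C'$. It gives
\[
  |\pi x-\pi_*\kappa_C|^2\lesssim h(x)
  \lesssim H+|\pi x-\pi_*\kappa_C|^2.
\]
Infinitely many points have $h\le H$, so~\eqref{eq:bog} on $C'$ gives
$|\pi_*\kappa_C-\kappa_{C'}|^2\lesssim H$.
\end{proof}

The last two lemmas concern a nonzero section $\sigma$ of a line bundle
on $X=C_1\times\dots\times C_n$. Expand $\sigma$ at a point in local
parameters $t_i$ of the factors. Its \emph{index} there, for positive
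weights $w_i$, is the least value of $\sum m_i/w_i$ over the monomials
$\prod t_i^{m_i}$ that occur. A \emph{leading exponent} is an exponent
$(m_i)$ attaining this minimum.

\begin{lemma}
\label{lem:liouville}
Let $\Phi:X\to A$ be a morphism, and suppose that $\bar M=\Phi^*\bar L$
has degree at most $d_i$ on the $i$th factor. Let $\sigma\in H^0(X,pM)$
be a small section of $\bar M(u)$, with leading exponent $(m_i)$ at
$x=(x_i)$. Then for $0<\eta\le\frac12$,
\[
  0\le h_{\bar M}(x)+u
  +\sum_i\frac{m_i}{p}\bigl(\ell(x_i)+\log\eta^{-1}\bigr)
  +n\eta^2\sum_id_i.
\]
\end{lemma}

\begin{proof}
We work on the product of the discs $\iota_v$ about the $x_i$. For
finite $v$, the N\'eron mapping property shows that $\Phi-\Phi(x)$ sends
this polydisc into the residue class of the origin of the N\'eron model.
On the identity component, the canonical metric of any translate of $L$
comes from a line bundle on the model~\cite{MB}. So $M$ has a generator
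of constant norm on the polydisc.

For infinite $v$, lift $\Phi-\Phi(x)$ to a map $\sum_iy_i(z_i)$ into the
Lie algebra of $A$, with $y_i(z)=\sum_{j\ge1}a_{ij}z^j$. There is a
generator of $M$ with norm $\exp(-Q(\sum y_i))$, where $Q$ is the
hermitian form giving the curvature of~$\bar L$. The $i$th disc is
embedded in $C_i$, so its curvature mass $2\sum_jjQ(a_{ij})$ is at
most~$d_i$. Cauchy--Schwarz then gives
$Q(\sum y_i)\le n\eta^2\sum d_i$ when all $|z_i|\le\eta$.

The coefficient of $\prod t_i^{m_i}$ in $\sigma$ is a well defined
nonzero element $b$ of the fiber of $pM$ at~$x$. By Cauchy's inequality,
its norm for $p\bar M(u)$ satisfies
\[
  \|b\|_v\prod_i|(t_i\circ\iota_v)'(0)|_v^{m_i}\le
  \begin{cases}
    1&\text{if $v$ is finite,}\\
    \eta^{-\sum m_i}\exp(pn\eta^2\sum d_i)&\text{if $v$ is infinite.}
  \end{cases}
\]
Now use $p(h_{\bar M}(x)+u)=-\sum n_v\log\|b\|_v$.
\end{proof}

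Our zero estimate is a variant of Dyson's lemma~\cite{EV}, proved by the
methods of Faltings~\cite{Fa91} and Nakamaye~\cite{Nak}. The feature we
need is that its hypothesis compares each weight only with the next
degree.

\begin{lemma}
\label{lem:zero}
Let $M$ be a nef integral line bundle on $X$ of degree at most $d_i$ on
the $i$th factor. Let $w_i\le d_i$ be positive integers with
$w_i\ge2nd_{i+1}$ for $i<n$. Suppose that a nonzero section $\sigma$ of
$M$ has index at least $1$ at $N$ points, no two of which share a
coordinate. Then
\[
  N\le(16gn^2)^n\prod_id_i/w_i.
\]
\end{lemma}

\begin{proof}
For $0\le j\le n$, let $V_j$ be the closed set on which the index is at
least $\frac12+\frac j{2n}$.

We claim that some coordinate is constant on each component of~$V_0$.
Otherwise $V_0$ contains a curve dominating every factor. On suitable
complex discs $U_i\subset C_i$, a branch of it has equations
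$t_1=\dots=t_n$. Put $\sigma_1=\sigma$. Given a nonzero section
$\sigma_i$ on $U_i\times C_{i+1}\times\dots\times C_n$, its order $a_i$
along $t_i=t_{i+1}$ is at most~$d_{i+1}$. The restriction of
$(\partial/\partial t_i)^{a_i}\sigma_i$ to this hypersurface is a nonzero
section $\sigma_{i+1}$ on $U_{i+1}\times C_{i+2}\times\dots\times C_n$.
Since $w_i\ge w_{i+1}$, this step lowers the index at each point of the
branch by at most $a_i/w_i\le1/(2n)$. But $\sigma_n$ has index zero at a
general point, so $\sigma$ has index less than $\frac12$ there. This
proves the claim.

Through each of the $N$ points choose nested components of
$V_n,\dots,V_0$. Their dimensions lie between $0$ and $n-1$, so two
consecutive ones coincide. Thus the point lies on a common component $Z$
of some $V_j$ and $V_{j+1}$. By the claim, different points give
different~$Z$. Choose $I\subset\{1,\dots,n\}$ so that
$Z\to\prod_{i\notin I}C_i$ is dominant and generically finite. There are
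at most $4^n$ pairs $(j,I)$, and we count the $Z$ belonging to one pair.
Let $X_I$ be a general fiber of $X\to\prod_{i\notin I}C_i$. These $Z$
give distinct points $z\in V_{j+1}\cap X_I$, each isolated in
$V_j\cap X_I$.

Put $M'=M+\sum w_iK_{C_i}$. Starting from the cycle $X_I$, repeat the
following step $\#I$ times. First discard the components that contain
no~$z$. A remaining component $Y$ is not contained in~$V_j$. Let $(m_i)$
be a leading exponent of $\sigma$ at a general point of~$Y$. The
corresponding derivative of $\sigma$ is a nonzero section of
$M+\sum m_iK_{C_i}$ on $Y$, with $m_i\le w_i$. Replace $Y$ by its
divisor. The $M'$-degree of the cycle does not increase, so we end with
a zero-cycle of degree at most
\[
  M'^{\#I}\cdot X_I\le n!\prod_{i\in I}2gd_i.
\]
Here we used that a nef bundle of degrees $b_1,\dots,b_q$ on a product
of $q$ curves has self-intersection at most $q!\prod b_i$. This holds
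because its $p$th power has at most $\prod(pb_i+1)$ independent
sections.

Let $\mathfrak a$ be the ideal of functions on $X_I$ with index at least
$1$ at~$z$. Its Samuel multiplicity is $\prod_{i\in I}w_i$. Each
derivative used above has index at least $1/(2n)$ at $z$, so its $2n$th
power lies in~$\mathfrak a$. Cutting a cycle by an element of
$\mathfrak a$ does not decrease its $\mathfrak a$-multiplicity
\cite[Theorem~14.9]{Mat}. So $z$ occurs in the final cycle with
coefficient at least $\prod_{i\in I}w_i/(2n)$. Hence there are at most
$n!\prod_{i\in I}4gnd_i/w_i$ points $z$, and the lemma follows.
\end{proof}

\section{A Height Inequality Independent of the Degree}
\label{sec:height}

On $C\times C$, let $\Delta$ be the diagonal, and let $F$ be the sum of a
horizontal and a vertical fiber. For $f:C\to A$, let $\Theta_f$ be the
pullback of $L$ by $(x,y)\mapsto f(x)-f(y)$. Then
\[
  F^2=F\Delta=2,\quad\Delta^2=2-2g_C,\quad
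  \Theta_fF=2d(f),\quad\Theta_f\Delta=0.
\]
The classes $(g_C-1)F+\Delta$ and $(g_C+1)F-\Delta$ are nef, since they
are the pullbacks of the theta divisor by the difference and sum maps.

\begin{proposition}
\label{prop:height}
Let $\pi:C\to C'$ be a cover and let $R=C\times_{C'}C$. Let $f:C\to A$
satisfy $d(f)=1$, and let $0<\delta\le1$. Suppose that
\[
  \Theta_f\cdot T\ge\delta\,F\cdot T
  \qquad\text{for every irreducible curve $T\not\subset R$.}
\]
Then, with an absolute constant $c$,
\[
  H(C')+h_{C'}(\pi x)\le(g/\delta)^c\,\|f(x)\|^2
  \qquad\text{for almost all $x\in C(\Qbar)$.}
\]
\end{proposition}

\begin{proof}
In this proof $\lesssim$ hides an absolute power of $g/\delta$. We may
assume that $\delta$ is rational. Put $\Theta=\Theta_f$,
$\epsilon=\delta/8$ and $M=\Theta-\epsilon F$.

\subsection*{Step I: The Zariski decomposition of $M$}
Let
\[
  Q=F+\frac{R}{(g_{C'}-1)\deg\pi}.
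\]
Pulling back the two nef classes from $C'\times C'$ shows that $Q$ and
$4F-Q$ are nef. Also $Q$ has degree zero on every component of $R$, so
$Q^2=QF\ge2$. By hypothesis $\Theta-2\epsilon Q$ is nef. Hence
$\Theta-\epsilon Q$ is nef with square at least $2\epsilon^2$.

Now $M$ is the sum of $\Theta-\epsilon Q$ and a positive multiple
of~$R$. So the positive part $P$ of its Zariski decomposition is the sum
of $\Theta-\epsilon Q$ and an effective divisor supported on~$R$.
Therefore
\begin{equation}
\label{eq:P}
  2\epsilon^2\le P^2=PM=\vol(M)\le2,\qquad
  PT\ge\tfrac12\delta FT\quad\text{for }T\not\subset R.
\end{equation}

\subsection*{Step II: An arithmetic decomposition}
Let $\bar\Lambda=f^*\bar L$ and fix $e>e(\bar\Lambda)$, so that
$\bar\Lambda^2\le2e$. Let $\bar F$ be the sum of the two pullbacks of
$\bar\Lambda$ to $C\times C$. By the parallelogram law,
$2\bar F-\bar\Theta$ is nef, whence
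\[
  \bar\Theta^2\bar F\le4\bar F^3=24\bar\Lambda^2\le48e.
\]
Let $t\ge4g^2/\epsilon^2$ be a parameter. The implied constants below do
not depend on it. Put $u=te$ and
$\bar M=(\bar\Theta-\epsilon\bar F)(u)$. Theorem~\ref{thm:facts}(b) gives
$\avol(\bar M)\ge3u(P^2-6/t)$. So on a birational model we can write
\[
  \bar M=\bar W+\bar E,\qquad \bar W^3\ge3u(P^2-7/t),
\]
with $\bar E$ effective and $\bar W$ as in Theorem~\ref{thm:facts}(c).

The pairs $(x,y)$ with $\|f(x)\|^2,\|f(y)\|^2\le e$ are Zariski dense,
so $e(\bar W)\le e(\bar M)\le u(1+4/t)$. Theorem~\ref{thm:facts}(a) then
gives $W^2\ge P^2-15/t$. By the Hodge index theorem,
$WP\ge\min\{W^2,P^2\}$, and hence $EP\le15/t$.

Push $E$ and $W$ forward to $C\times C$. By~\eqref{eq:P}, the part of
$E$ not supported on $R$ has $F$-degree at most $30/(\delta t)$. On the
other hand $(M-E)\Delta\ge0$ and $M\Delta=-2\epsilon$, so $\Delta$ occurs
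in $E$ with coefficient at least $\epsilon/g$.

\subsection*{Step III: Restriction to a fiber}
For almost all $x$, the fiber $\{x\}\times C$ is not a component of $E$
and the birational model is an isomorphism over it. Put $q=\|f(x)\|^2$.
On this fiber,
\[
  \bar\Theta_x(u)=\epsilon\bar\Lambda(q)+\bar W_x+\bar E_x.
\]
Since $2\bar\Lambda(q)-\bar\Theta_x$ is nef, we have
$\bar\Theta_x\bar\Lambda\le4e+2q$. So $\bar\Theta_x$, $\bar W_x$ and
$\bar E_x$ each have intersection number between $0$ and $5u+2q$ with
$\bar\Lambda$. For a nef bundle $\bar D$ of degree $b$,
Theorem~\ref{thm:facts}(d) gives $|D-b\Lambda|^2\le2b\bar D\bar\Lambda$.
Applying this to $\bar\Theta_x$ and $\bar W_x$, whose degrees are at
most~$1$, we find that
\begin{equation}
\label{eq:Ex}
  |E_x-(\deg E_x)\Lambda|^2\ll u+q.
\end{equation}

Write
\[
  \pi_*E_x=a(\pi x)+\Gamma+\sum_za_z(\pi z).
\]
The first term comes from the components of $R$, so $a\ge\epsilon/g$.
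The divisor $\Gamma$ comes from the components $C\times\{y\}$, and the
sum comes from all the others. Thus
\[
  \sum a_z\lesssim1/t,\qquad
  \sum a_z\|f(z)\|^2\le\bar E_x\bar\Lambda\ll u+q.
\]
None of $a$, $\Gamma$, $\sum a_z$ depends on~$x$. For almost all $x$, the
points $z$ avoid any given finite set. Define a class $\alpha$ of degree
one on $C'$, independent of $x$, by
\[
  a\alpha=(\deg E_x)\pi_*\Lambda-\Gamma-\Bigl(\sum a_z\Bigr)\kappa_{C'}.
\]
Since $|\pi_*D|^2\le g|D|^2$, it follows from~\eqref{eq:Ex} and
Cauchy--Schwarz that
\begin{equation}
\label{eq:self}
  |\pi x-\alpha|^2\lesssim u+q+\frac1t\sum a_zh_{C'}(\pi z).
\end{equation}

\subsection*{Step IV: Absorbing the last term}
Let $\beta$ be the infimum of the $b\ge0$ such that
\[
  h_{C'}(\pi z)\le t\|f(z)\|^2+b\qquad\text{for almost all }z.
\]
It is finite because $t\Lambda-\pi^*N_{C'}$ has positive degree. Using
$b=\beta+e$ in~\eqref{eq:self} gives
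\[
  |\pi x-\alpha|^2\lesssim q+te+\beta/t\qquad\text{for almost all }x.
\]
Infinitely many $x$ have $q\le e$, so~\eqref{eq:bog} gives
$H(C')+|\alpha-\kappa_{C'}|^2\lesssim te+\beta/t$. Thus there is a
$t_0\lesssim1$, independent of $t$, such that
\[
  H(C')+h_{C'}(\pi x)\le t_0(q+te+\beta/t)\qquad\text{for almost all }x.
\]
Choose $t\lesssim1$ with $t\ge2t_0$. The definition of $\beta$ now gives
$\beta\le t_0te+\beta/2$. So $\beta\lesssim e$, and
$H(C')+h_{C'}(\pi x)\lesssim q+e$ for almost all~$x$.

In particular $H(C')\lesssim e$ for every $e>e(\bar\Lambda)$, which shows
that $e(\bar\Lambda)>0$. Take $e=2e(\bar\Lambda)$. Then almost all $x$
have $q\ge e/4$, and the proposition follows.
\end{proof}

The next lemma produces covers to which Proposition~\ref{prop:height}
applies. For a cover $C\to C'$ of degree $m$, the \emph{average} of $f$
is $m^{-1}$ times its trace. We regard it as a map, defined up to
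torsion, on $C'$ or on~$C$. Averaging is an orthogonal projection for
the form~$d$.

\begin{lemma}
\label{lem:descent}
Suppose that $d(f)=1$ and $\Theta_f^2\ge1$, and let
$0\le\delta\le(1000g)^{-2}$. Let $R(\delta)$ be the equivalence relation
generated by the irreducible curves $T\subset C\times C$ with
$\Theta_fT\le\delta FT$. Then $R(\delta)=C\times_{C'}C$ for a curve $C'$
of genus at least $2$, and the average $f'$ of $f$ for $C\to C'$
satisfies
\[
  d(f-f')\le100g^2\delta.
\]
\end{lemma}

\begin{proof}
Let $T$ be any reduced curve with $\Theta_fT\le b/10$, where $b=FT$. The
classes $\Theta_f-F$ and $T-\frac b2F$ are orthogonal to~$F$. The first
has square at least $-1$, and their product is at most $-0.9b$. So the
Hodge index theorem gives $T^2\le b^2/2-0.81b^2$. Adjunction gives
$T^2\ge-(2g-2)b$. Therefore
\begin{equation}
\label{eq:neg}
  T^2<0\qquad\text{and}\qquad FT\le7g.
\end{equation}

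In particular, the generating curves form a finite union $T_1$. It is
symmetric, contains $\Delta$, and contains no fiber. Let $T_m$ be its
$m$-fold composite, where $m\le7g$. A component $T$ of $T_m$ is the image
under $(p_0,p_m)$ of a smooth curve with maps $p_0,\dots,p_m$ to $C$,
where each $(p_{i-1},p_i)$ maps into~$T_1$. Let $D$ be the largest of the
numbers $\deg p_i=d(f\circ p_i)$. Then
$d(f\circ p_{i-1}-f\circ p_i)\le2\delta D$, and the triangle inequality
gives
\[
  d(f\circ p_i-f\circ p_j)\le2m^2\delta D\le10^{-4}D
  \qquad\text{for all }i,j.
\]
Hence every $p_i$ has degree at least $D/2$, and
$\Theta_fT\le100g^2\delta FT$.

So~\eqref{eq:neg} applies to $T_m$. The curves $T_m$ increase with $m$
and $FT_1\ge2$, so they stabilize before $m$ reaches $7g$. Thus
$R=R(\delta)$ is a curve with $\Theta_fR\le100g^2\delta FR$. It equals
$C\times_{C'}C$, where $C'$ is the normalization of the image of
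$x\mapsto R(x)$ in a symmetric power of~$C$. Since $R^2<0$, the diagonal
of $C'\times C'$ has negative square, so $g_{C'}\ge2$.

Finally, $m$ vectors $v_i$ with mean $\bar v$ satisfy
$\sum_{i,j}|v_i-v_j|^2=2m\sum_i|v_i-\bar v|^2$. Apply this to the
derivatives of $f$ on the sheets of $C\to C'$ and integrate over $C'$.
The result is $d(f-f')=\Theta_fR/FR$.
\end{proof}

\section{Torsion Points on Curves of Given Genus}
\label{sec:torsion}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
The hypothesis says that the pullback of holomorphic one-forms by $f$
has rank at least~$2$. Given finitely many points of $f^{-1}(A_\tors)$,
spread all the data out over a variety over $\Qbar$ and specialize at a
general point. The points stay distinct and torsion, and the rank is
unchanged. So is $r(C)$, which is a constructible function on the moduli
space because the relevant Hurwitz spaces are of finite type. We may
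therefore take $k=\Qbar$.

Translate by a torsion value of $f$, and replace $A$ by the subvariety
that the image generates. Then $J(C)\to A$ is surjective and
$q=\dim A\ge2$. The abelian subvariety of $J(C)$ complementary to the
kernel is isogenous to~$A$. Choose $L$ so that its pullback to this
subvariety is $1/q$ times the restriction of the theta class. The
curvature of $f^*L$ is then $q^{-1}\sum_{j\le q}|\omega_j|^2$ with
orthonormal forms $\omega_j$, so
\[
  d(f)=1,\qquad\Theta_f^2=2-2/q\ge1.
\]
We may multiply $f$ by an integer and rescale $L$, so we can assume that
all the averages below are morphisms.

We use two parameters $\delta_0^{-1}$ and $G$, both large absolute powers
of~$g$. The first is fixed in Step~III, using only the constants in
Lemma~\ref{lem:compare}. Implied constants may depend on its exponent.
The parameter $G$ is chosen last, and implied constants do not depend on
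it.

\subsection*{Step I: The tower}
For $0\le\delta\le\delta_0$, the relations of Lemma~\ref{lem:descent}
take distinct values
\[
  R(\delta_0)=R_0\supsetneq R_1\supsetneq\dots\supsetneq R_r=R(0).
\]
They define covers $C\to C_r\to\dots\to C_0$, so $r\le r(C)$. For
$i\ge1$, let $\delta_i$ be the least $\delta$ with $R(\delta)=R_{i-1}$.
These numbers are rational, and $0<\delta_r<\dots<\delta_1\le\delta_0$.
Let $f_i$ be the average of $f$ for $C\to C_i$. Then $f_r=f$ up to
torsion, and
\begin{align}
  \Theta_fT&\ge\delta_iFT
    &&\text{for irreducible }T\not\subset R_i,\label{eq:sep}\\
  d(f-f_{i-1})&\le100g^2\delta_i&&\text{for }i\ge1.\label{eq:near}
\end{align}
Write $H_i=H(C_i)$, and write $h_i$ for $h_{C_i}$, viewed also as a
function on any cover of~$C_i$.

\subsection*{Step II: The heights of the curves}
By~\eqref{eq:sep} and Proposition~\ref{prop:height},
\begin{equation}
\label{eq:gen0}
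  H_0\lesssim\|f(x)\|^2\qquad\text{for almost all }x\in C.
\end{equation}
For $i\ge1$, consider the map $\Psi:C\to A\times J(C_{i-1})$ given by
$f-f_{i-1}$ and the Abel--Jacobi map. Polarize the target so that the
height of $\Psi(x)$ is
$\delta_i^{-1}\|f(x)-f_{i-1}(x)\|^2+h_{i-1}(x)$. By~\eqref{eq:near} we
have $1\le d(\Psi)\lesssim1$.

We claim that $\Theta_\Psi T\ge FT$ for every irreducible
$T\not\subset R_i$. If $T\subset R_{i-1}$, then
$\Theta_{f-f_{i-1}}T=\Theta_fT$, and~\eqref{eq:sep} applies. Otherwise
the Jacobian factor suffices, since it contributes the pullback of
$2((g_{C_{i-1}}-1)F+\Delta)$. So Proposition~\ref{prop:height} gives
\begin{equation}
\label{eq:geni}
  H_i\lesssim\delta_i^{-1}\|f(x)-f_{i-1}(x)\|^2+h_{i-1}(x)
  \qquad\text{for almost all }x.
\end{equation}

Choose a small section of $\bar N_{C_0}(1)$ that does not vanish at the
image of any exception to~\eqref{eq:gen0} or~\eqref{eq:geni}. Pull its
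divisor back to any curve in the tower and scale it to degree one. This
gives a probability measure, whose expectation we denote by~$\EE$. The
same pullback and scaling turn $\bar N_{C_0}(1)$ into a nef bundle
$\bar B$ of degree one. Since the section is small,
\begin{equation}
\label{eq:mean}
  \EE h_{\bar\Lambda}\le\bar\Lambda\bar B
  \qquad\text{for every nef }\bar\Lambda.
\end{equation}
In particular $\EE h_0\lesssim H_0$. Put
\[
  S=\EE\|f\|^2.
\]
The measure on $C$ is pulled back from $C_0$, so $f_i$ is the
conditional expectation of $f$ given the image in~$C_i$. Hence
$\EE\|f-f_{i-1}\|^2\le S$. Taking expectations in~\eqref{eq:gen0}
and~\eqref{eq:geni} and using Lemma~\ref{lem:compare}(a,c), we obtain
\[
  1\lesssim H_0\lesssim S,\qquad H_i\lesssim S/\delta_i+H_{i-1}.
\]
Define
\[
  w_0=G^{-r-1},\qquad w_i=\min\{w_{i-1},\delta_i\}/G.
\]
If $G$ is large enough, induction on $i$ gives both
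\begin{equation}
\label{eq:Hi}
  H_i\le S/w_i\qquad\text{and}\qquad\delta_iH_i\le G^{i+1}S\le S/w_0.
\end{equation}

\subsection*{Step III: The heights of the torsion points}
Put $\phi_0=f_0$, $\phi_i=f_i-f_{i-1}$ and
$a=\sum_i\phi_i(\kappa_{C_i})$. By~\eqref{eq:near}, $d(f_0)\ge\frac12$ on
$C$. For every $y\in C$, Lemma~\ref{lem:compare}(b,c)
with~\eqref{eq:near} and~\eqref{eq:Hi} gives
\begin{equation}
\label{eq:tail}
  \bigl\|f(y)-a-\bigl(f_0(y)-f_0(\kappa_{C_0})\bigr)\bigr\|^2
  \lesssim\sum_{i\ge1}\delta_ih_i(y)
  \lesssim S/w_0+\delta_0h_0(y).
\end{equation}
Some $y$ in the support of our measure has
$\|f(y)\|^2+h_0(y)\lesssim S$. Using this point in~\eqref{eq:tail} shows
that $\|a\|^2\lesssim S/w_0$.

Now suppose that $f(x)$ is torsion. Lemma~\ref{lem:compare}(b)
and~\eqref{eq:tail} give
\[
  h_0(x)\lesssim H_0+\|f_0(x)-f_0(\kappa_{C_0})\|^2
  \lesssim S/w_0+\delta_0h_0(x).
\]
The constant multiplying $\delta_0h_0(x)$ does not depend on $\delta_0$.
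We fix $\delta_0\le(1000g)^{-2}$ so that this term is at most
$h_0(x)/2$. Then $h_0(x)\lesssim S/w_0$. By Lemma~\ref{lem:compare}(a,c)
and~\eqref{eq:Hi}, the image $x_i$ of $x$ in $C_i$ satisfies
\begin{equation}
\label{eq:cost}
  \ell(x_i)\lesssim H_i+h_0(x)\lesssim S/w_i.
\end{equation}

\subsection*{Step IV: Separating the variables}
Call $i$ a \emph{break} if $i=r$ or $\delta_{i+1}\le w_i/G$. Let
$i_1<\dots<i_n=r$ be the breaks. Put $W_j=w_{i_j}$, and put
\[
  \psi_1=f_{i_1},\quad D_1=1,\qquad
  \psi_j=f_{i_j}-f_{i_{j-1}},\quad D_j=\delta_{i_{j-1}+1}\quad(j\ge2).
\]
Then $f=\sum\psi_j$ up to torsion, and $d(\psi_j)\le100g^2D_j$. If $i-1$
is a break, then $w_i=\delta_i/G$. If it is not, then
$w_i\ge w_{i-1}/G^2$. Consequently
\begin{equation}
\label{eq:scales}
  GD_{j+1}\le W_j\le D_j,\qquad\prod_jD_j/W_j\le G^{3r+1},
\end{equation}
where we set $D_{n+1}=0$.

On $X=C_{i_1}\times\dots\times C_{i_n}$, let $\bar\Sigma$ be the pullback
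of $\bar L$ by $(y_j)\mapsto\sum\psi_j(y_j)$, and let $\bar B_j$ be the
pullback of $\bar B$ from the $j$th factor. Define
\[
  \bar M=\bar\Sigma+\sum_{j\ge2}\beta_j\bar B_j,
  \qquad\beta_j=100g^2nD_j.
\]
This bundle is nef. Up to a twist by a constant, it is pulled back from
an abelian variety as in Lemma~\ref{lem:liouville}. Its degrees on the
factors are at most $d_1=1$ and $d_j=(1+1/n)\beta_j$. If $f(x)$ is
torsion, then by Step~III the image of $x$ in $X$ satisfies
\begin{equation}
\label{eq:point}
  h_{\bar M}(x)\lesssim D_2(1+h_0(x))\lesssim S/G.
\end{equation}

\subsection*{Step V: A small section}
We claim that $I=\bar\Sigma^2\bar B_2\cdots\bar B_n$ satisfies
$S\lesssim I$.

Every curve $T\subset C\times C$ has
\[
  \Theta_{f-\psi_1}T\le2d(f-\psi_1)FT\le200g^2D_2FT
  \le\tfrac14\delta_0FT
\]
when $G$ is large. So~\eqref{eq:sep} and the triangle inequality give
$\Theta_{\psi_1}T\ge\frac14\delta_0FT$ for irreducible
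$T\not\subset R_0$. Proposition~\ref{prop:height} therefore applies to
$\psi_1+b$ for every $b\in A(\Qbar)$. It shows that the bundle
$\bar\Lambda_b=(\psi_1+b)^*\bar L$ on $C_{i_1}$ satisfies
$h_{\bar B}\lesssim h_{\bar\Lambda_b}$ at almost all points. The degree
of $\Lambda_b$ lies between $1/(2g)$ and $1$. By~\eqref{eq:mean} and
Theorem~\ref{thm:facts}(a),
\[
  \EE\|\psi_1+b\|^2\le\bar\Lambda_b\bar B\le(\bar\Lambda_b+\bar B)^2
  \lesssim e(\bar\Lambda_b+\bar B)\lesssim e(\bar\Lambda_b)
  \lesssim\bar\Lambda_b^2.
\]

Now let $y_1,\dots,y_n$ be independent random points of the factors
of~$X$. Compute $I$ using the small sections of
$\bar B_2,\dots,\bar B_n$. All the bundles are nef, so the local terms
are nonnegative. This gives $I\ge\EE\bar\Lambda_b^2$ with
$b=\sum_{j\ge2}\psi_j(y_j)$. Therefore
\[
  I\gtrsim\EE\Bigl\|\sum_j\psi_j(y_j)\Bigr\|^2
  =\sum_j\EE\|\psi_j\|^2=S.
\]
The first equality holds because the $y_j$ are independent and
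$\EE\psi_j=0$ for $j\ge2$. The second holds because differences of
successive conditional expectations are orthogonal. The claim is proved.

Expanding $\bar M^{n+1}$, and bounding $M^n$ as in the proof of
Lemma~\ref{lem:zero}, we get
\[
  \bar M^{n+1}\ge\frac{(n+1)!}2\,I\prod_{j\ge2}\beta_j,\qquad
  M^n\le n!\prod_jd_j\le3\,n!\prod_{j\ge2}\beta_j.
\]
By Theorem~\ref{thm:facts}(b), the bundle $\bar M(-I/7)$ has a small
section $\sigma\in H^0(X,pM)$. Passing to a power, we may make $p$ as
divisible as we like.

\subsection*{Step VI: Counting}
Since $1\lesssim S\lesssim I$, there is an $\eta\le\frac12$ with
$\eta^{-1}\lesssim1$ and $n\eta^2\sum d_j\le I/28$. Suppose that $f(x)$
is torsion. For large $G$, inequality~\eqref{eq:point} gives
$h_{\bar M}(x)\le I/28$. By Lemma~\ref{lem:liouville}
and~\eqref{eq:cost}, every leading exponent $(m_j)$ of $\sigma$ at the
image of $x$ satisfies
\[
  \frac I{14}\le\sum_j\frac{m_j}p\bigl(\ell(x_{i_j})+\log\eta^{-1}\bigr)
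  \lesssim S\sum_j\frac{m_j}{pW_j}.
\]
So $\sigma$ has index at least $1$ there for the weights $p\tau W_j$.
Here $\tau\le1$ is an absolute negative power of $g$ that does not depend
on~$G$.

We have $d_{j+1}\lesssim D_{j+1}\le W_j/G$. So for large $G$ the
hypothesis $\tau W_j\ge2nd_{j+1}$ of Lemma~\ref{lem:zero} holds. This is
the last condition on~$G$. Points of $C$ with distinct images in $C_0$
share no coordinate in $X$, and $C\to C_0$ has degree less than~$g$.
Lemma~\ref{lem:zero} and~\eqref{eq:scales} therefore give
\[
  \#f^{-1}(A_\tors)\le g\,(16gn^2)^n\prod_j\frac{d_j}{\tau W_j}
  \le g^{O(n)}G^{3r+1}.
\]
Since $n\le r+1$, this is $g^{O(r+1)}$.
\end{proof}

\section{Common Divisors on Elliptic Curves with Constant $j$-Invariant}
\label{sec:gcd}

Now let $C/k$ be a smooth projective curve of any genus $g\ge0$, and let
$K=k(C)$. Let $E_1,E_2$ be elliptic curves over $K$. A point
$P\in E_i(K)$ gives a section $\sigma_P$ of the minimal elliptic
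surface, and we write $\bar O$ for the zero section. We use the
terminology of~\cite{Sil}.

\begin{definition}
For nonzero $P_i\in E_i(K)$, the divisor $\GCD(P_1,P_2)$ is the pointwise
minimum of $\sigma_{P_1}^*\bar O$ and $\sigma_{P_2}^*\bar O$. The points
are \emph{independent} if the only $K$-homomorphisms $u:E_1\to E_1$ and
$v:E_2\to E_1$ with $u(P_1)=v(P_2)$ are $u=v=0$.
\end{definition}

Theorem~\ref{thm:intro} is the case $g=0$ and $E_1=E_2$ of the next
result.

\begin{theorem}
\label{thm:gcd}
There is an absolute constant $c$ with the following property. Suppose
that $j(E_1),j(E_2)\in k$, and let $s$ be the number of points of $C$ at
which $E_1$ or $E_2$ has bad reduction. Put
\[
  B=\exp\bigl(c\log^2(g+s+2)\bigr).
\]
Let $P_1\in E_1(K)$ and $P_2\in E_2(K)$ be independent.
\begin{enumerate}
\item[(a)] There is an effective divisor $\Dcal$ with $\deg\Dcal\le B$
such that
\[
  \GCD(n_1P_1,n_2P_2)\le\Dcal\qquad\text{for all $n_1,n_2\ge1$.}
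\]
\item[(b)] There is a set of at most $B$ primes such that
\[
  \GCD(nP_1,nP_2)=\GCD(P_1,P_2)
\]
for every $n$ divisible by none of them. These $n$ have density at least
$1/(B+1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each $E_i$ is a twist of a curve $E_i'/k$, and it splits over a cyclic
extension of degree at most $6$ that is unramified at the good places.
So both split over a cover $C'\to C$ of genus $g'\le36(g+s+1)$. The
points $P_i$ become morphisms $\tau_i:C'\to E_i'$. Put
$f=(\tau_1,\tau_2)$.

Let $\gamma'\in C'$ lie over $\gamma\in C$. A minimal equation for $E_i$
at $\gamma$ is integral at $\gamma'$, while an equation for $E_i'$ over
$k$ is minimal there. Their $x$-coordinates are thus related by
$x=u^2x'+b$ with $u,b$ regular at~$\gamma'$. Comparing poles gives
\begin{equation}
\label{eq:ord}
  \ord_\gamma\sigma_{nP_i}^*\bar O\le\ord_{\gamma'}(n\tau_i)^*(O).
\end{equation}
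In particular, $f(\gamma')$ is torsion whenever $\gamma$ lies in the
support of some $\GCD(n_1P_1,n_2P_2)$. If $f$ takes no torsion value, we
are done with $\Dcal=0$. So suppose that it takes one.

Independent points have infinite order, so both $\tau_i$ are
nonconstant. If $f(C')$ were a translate of an elliptic curve, it would
be a torsion translate. We would then have $NP_1=v(P_2)$ for some
$N\ge1$ and some isogeny $v$ over~$\bar K$. Every Galois conjugate of $v$
agrees with $v$ at the nontorsion point $P_2$, so $v$ would be defined
over~$K$ (cf.~\cite[Lemma~5]{Sil}). This contradicts independence. Hence
$g'\ge2$ and Theorem~\ref{thm:torsion} applies to~$f$.

Multiplication by $n$ is \'etale, so for $i=1$ the right side
of~\eqref{eq:ord} is at most the ramification index of $\tau_1$
at~$\gamma'$. By the Hurwitz formula, the pointwise maximum $\Dcal$ of
all the divisors $\GCD(n_1P_1,n_2P_2)$ satisfies
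\[
  \deg\Dcal\le\#f^{-1}\bigl((E_1'\times E_2')_\tors\bigr)+2g'-2.
\]
This proves~(a).

For $\gamma\in C$, the integers $n$ such that both $\sigma_{nP_i}$ meet
$\bar O$ over $\gamma$ form a subgroup $m_\gamma\ZZ$. It is zero unless
$\gamma$ is in the support of~$\Dcal$. If $m_\gamma=1$, then
$\ord_\gamma\sigma_{nP_i}^*\bar O$ does not depend on $n\ge1$,
by~\cite[Lemma~4]{Sil}. So the equality in (b) holds once we exclude one
prime factor of each $m_\gamma>1$. The integers prime to $t$ given
primes have density at least $\prod_{j=2}^{t+1}(1-1/j)=1/(t+1)$.
\end{proof}

\begin{remark}
\label{rem:lower}
The bound must grow at least linearly in each of $g$ and~$s$. Let $F$ be
a separable cubic with $F(0)\ne0$. The genus two curve $y^2=F(T^2)$ has
independent maps $(T^2,y)$ and $(T^{-2},yT^{-3})$ to the elliptic curves
$y^2=F(x)$ and $y^2=x^3F(1/x)$. Both send the six Weierstrass points to
points of order two. Pulling back to an \'etale cover of degree $g-1$
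gives an example with $s=0$ and $\deg\GCD(2P_1,2P_2)\ge6(g-1)$.

For examples with $g=0$, view the two maps as points on quadratic twists
over~$k(T)$. Substitute $T=T_0+p(U)^2$, where $F(T_0^2)=0$ and $p$ is
separable of degree~$d$. Over $k(U)$ there are at most $10d$ bad places,
and the $d$ roots of $p$ lie in the support of $\GCD(2P_1,2P_2)$.
\end{remark}

\begin{remark}
\label{rem:open}
The best conceivable statement is Theorem~\ref{thm:gcd} with
$B=O(g+s+1)$ and no condition on the $j$-invariants. We fall short of it
in two ways. First, our argument loses a power of the genus at each level
of the tower, so it gives a polynomial bound only when $r(C')$ is
bounded. Second, it uses constant $j$ in an essential way, since
Sections~\ref{sec:height} and~\ref{sec:torsion} both add values taken at
different points of the base.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AR} N.~Ailon, Z.~Rudnick, Torsion points on curves and common
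divisors of $a^k-1$ and $b^k-1$, \emph{Acta Arith.} 113 (2004).

\bibitem{BCT} F.~Barroero, L.~Capuano, A.~Turchet, Greatest common
divisor results on semiabelian varieties and a conjecture of Silverman,
\emph{Res. Number Theory} 10 (2024).

\bibitem{BDK} F.~Barroero, G.~A.~Dill, L.~K\"uhne, Intersecting a curve
in an abelian variety with multiples of another curve, arXiv:2610.10212.

\bibitem{Chen} H.~Chen, Arithmetic Fujita approximation, \emph{Ann. Sci.
\'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem{Cin} Z.~Cinkir, Zhang's conjecture and the effective Bogomolov
conjecture over function fields, \emph{Invent. Math.} 183 (2011).

\bibitem{dJ} R.~de~Jong, N\'eron--Tate heights of cycles on Jacobians,
\emph{J. Algebraic Geom.} 27 (2018).

\bibitem{DGH} V.~Dimitrov, Z.~Gao, P.~Habegger, Uniformity in
Mordell--Lang for curves, \emph{Ann. of Math.} 194 (2021).

\bibitem{DZ} P.~Dolce, F.~Zucconi, Uniform bounds for singularities of
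curves in abelian varieties, arXiv:2612.13526.

\bibitem{EV} H.~Esnault, E.~Viehweg, Dyson's lemma for polynomials in
several variables (and the theorem of Roth), \emph{Invent. Math.} 78
(1984).

\bibitem{Fa91} G.~Faltings, Diophantine approximation on abelian
varieties, \emph{Ann. of Math.} 133 (1991).

\bibitem{GGK} Z.~Gao, T.~Ge, L.~K\"uhne, The uniform Mordell--Lang
conjecture, arXiv:2105.15085.

\bibitem{GHT} D.~Ghioca, L.-C.~Hsia, T.~J.~Tucker, A variant of a theorem
by Ailon--Rudnick for elliptic curves, \emph{Pacific J. Math.} 295
(2018).

\bibitem{Ku} L.~K\"uhne, Equidistribution in families of abelian
varieties and uniformity, arXiv:2101.10272.

\bibitem{MZ} D.~Masser, U.~Zannier, Torsion points on families of
products of elliptic curves, \emph{Adv. Math.} 259 (2014).

\bibitem{Mat} H.~Matsumura, \emph{Commutative Ring Theory}, Cambridge
Univ. Press, 1986.

\bibitem{MB} L.~Moret-Bailly, Pinceaux de vari\'et\'es ab\'eliennes,
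\emph{Ast\'erisque} 129 (1985).

\bibitem{Nak} M.~Nakamaye, Dyson's lemma and a product theorem,
\emph{Invent. Math.} 121 (1995).

\bibitem{OAI} OpenAI, Effective Zilber--Pink for mixed Shimura varieties,
preprint, December 2026, \texttt{github.com/openai/math}.

\bibitem{Sil} J.~H.~Silverman, Common divisors of elliptic divisibility
sequences over function fields, \emph{Manuscripta Math.} 114 (2004);
numbering as in arXiv:math/0402016.

\bibitem{Stoll} M.~Stoll, Uniform bounds for the number of rational
points on hyperelliptic curves of small Mordell--Weil rank, \emph{J. Eur.
Math. Soc.} 21 (2019).

\bibitem{Voj} P.~Vojta, Siegel's theorem in the compact case, \emph{Ann.
of Math.} 133 (1991).

\bibitem{YYZ} J.~Yu, X.~Yuan, S.~Zhou, Quantitativity on the number of
rational points in the Mordell conjecture, preprint, 2026.

\bibitem{Yu08} X.~Yuan, Big line bundles over arithmetic varieties,
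\emph{Invent. Math.} 173 (2008).

\bibitem{Yu09} X.~Yuan, On volumes of arithmetic line bundles,
\emph{Compos. Math.} 145 (2009).

\bibitem{Yu21} X.~Yuan, Arithmetic bigness and a uniform Bogomolov-type
result, arXiv:2108.05625.

\bibitem{Zh93} S.~Zhang, Admissible pairing on a curve, \emph{Invent.
Math.} 112 (1993).

\bibitem{Zh95} S.~Zhang, Small points and adelic metrics, \emph{J.
Algebraic Geom.} 4 (1995).

\bibitem{Zh10} S.~Zhang, Gross--Schoen cycles and dualising sheaves,
\emph{Invent. Math.} 179 (2010).

\end{thebibliography}

\end{document}
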